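# Slow chaos in the descent of a spherical spin glass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how long two copies of an aging spherical $p$-spin model ($p\ge3$) stay together. If at age $t_w$ each receives an independent kick of squared size $\varepsilon$, they separate at a time of order $t_w+\ln^3(1/\varepsilon)$, and their overlap then decays to zero at least as a power law. For $t_w\le T^{-1/2}$, the same time scale governs copies driven by independent thermal noises at a low temperature $T=\varepsilon$. An infinitesimal perturbation is amplified by a factor whose logarithm is of exact order $t^{1/3}$. The limit $N\to\infty$ is taken first, and no aging ansatz is used.

## I. INTRODUCTION

A mean-field glass quenched to low temperature keeps moving, though ever more slowly. Correlation functions tell us how fast it leaves its past behind. They do not tell us for how long two slightly different copies follow the same route.

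Kurchan and Laloux [1] proposed that such a system travels along the borders between basins, with a Hessian that has negative eigenvalues at every finite time. For the $p$-spin model they recovered in this way the threshold energy of [2], and they observed numerically that the eigenbasis of the Hessian keeps turning. They also asked whether noise can still change the fate of an old system, and answered only for $p=2$. Barrat, Burioni and Mézard [3] argued, within the aging ansatz, that for $p>2$ two copies with independent noises become orthogonal, unlike those of the $p=2$ model [4].

Later work concentrated on the energy and on marginality. The approach to threshold as $t^{-2/3}$ is known from numerical solutions and scaling arguments [5,6]. Sellke [7] proved that low-temperature Langevin dynamics reaches the threshold, and Huang and Sellke [8] that it avoids stable minima. These proofs use the stability of trajectories over a fixed time, for which the general bound is $e^{Ct}$. To our knowledge the true rate of separation has not been determined. Here we obtain it, with upper and lower bounds of the same order.

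Write $\langle a,b\rangle=a\cdot b/N$. The configuration lies on the sphere $\langle x,x\rangle=1$ and has energy $-H(x)$, where $H$ is the centred Gaussian homogeneous polynomial with

$$\overline{H(x)H(y)}=\frac{N\langle x,y\rangle^p}{p(p-1)} .$$

This is the model of [1], with repeated indices retained and the energy divided by $\sqrt{p(p-1)/2}$. Gradient descent from a uniformly random point reads

$$\dot x=v(x)=\nabla H(x)-zx,\qquad z=\langle x,\nabla H(x)\rangle=-pe, \tag{1.1}$$

where $e$ is the energy density. In these units $e_{thres}=-2/p$. We set

$$\delta=2-z=p\,(e-e_{thres}),$$

which is minus the lower edge of the Hessian spectrum found in [1].

We consider two copies that coincide until time $t_w\ge0$, and two ways of splitting them.

**(K)** Both follow (1.1). At $t_w$ each is replaced by $\sqrt{1-\varepsilon}\,x+\sqrt\varepsilon\,n$, rescaled to the sphere, with its own standard Gaussian vector $n$. Here $0<\varepsilon\le1/2$.

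**(T)** Both follow Langevin dynamics at temperature $0<T\le1/2$, with the same noise until $t_w$ and independent noises afterwards. In this case we put $\varepsilon=T$.

Let $Q(t)$ be the limit in probability of their overlap as $N\to\infty$. In protocol (K), the amplification of a small squared distance is

$$A(t,t_w)=\lim_{\varepsilon\to0}\frac{1-Q(t)}{\varepsilon}.$$

We shall prove that these limits exist and that

$$\ln A(t,t_w)\asymp t^{1/3}\quad(t\gg 1+t_w),\qquad\qquad t_{\rm separation}\asymp t_w+\ln^3(1/\varepsilon).$$

Section II represents the infinite system as a gradient flow on a space of trees. Section III proves two inequalities on the geometry of that space. Section IV studies the Hessian and compares perturbations applied at different ages. The precise theorem and its proof are in Section V.

## II. TREES, LEAVES AND OVERLAPS

**The phase space at $N=\infty$**

Tree expansions of first-order algorithms were developed for matrices by Jones and Pesenti [9]. We use a version adapted to the $p$-spin model.

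Put $m=p-1$. A *tree* is either a leaf $k_a$, with a label $a$ from a finite set, or an ordered list $[\tau_1,\dots,\tau_m]$ of trees. Let $\mathcal H$ be the real Hilbert space with the trees as orthonormal basis, and extend the bracket multilinearly. Define

$$\eta(x)=m^{-1/2}[x,\dots,x],\qquad B_xy=m^{-1/2}\sum_{i=1}^m[x,\dots,\underset{i}{y},\dots,x],\qquad h(x)=\langle x,\eta(x)\rangle .$$

Since $B_x$ is the derivative of $\eta$, we have $\nabla h(x)=\eta(x)+B_x^*x$. The definitions give

$$\langle\eta(x),\eta(y)\rangle=\frac{\langle x,y\rangle^m}{m},\qquad B_x^*\eta(y)=\langle x,y\rangle^{m-1}y,\qquad B_x^*k_a=0, \tag{2.1}$$

and, for $\|x\|=1$,

$$\|B_xy\|^2=\|y\|^2+(m-1)\langle x,y\rangle^2. \tag{2.2}$$

The flow on the unit sphere of $\mathcal H$ is

$$\dot x=v=\nabla h(x)-zx,\qquad z=ph(x). \tag{2.3}$$

We allow finitely many kicks, at times $0=t_0\le t_1\le\dots$ and with sizes $\varepsilon_j$. In $\mathcal H$, kick $j$ is the map

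$$x\mapsto\sqrt{1-\varepsilon_j}\,x+\sqrt{\varepsilon_j}\,k_j .$$

The random start is kick $0$, with $\varepsilon_0=1$.

**Lemma 1.** *Run finitely many copies of (1.1), with finitely many Gaussian kicks. At fixed times, their overlaps and their values of $z$ converge in probability to those of (2.3), each independent Gaussian vector being replaced by its own leaf.*

*Proof.* We use the state evolution theorem of El Alaoui, Montanari and Sellke [10, Proposition 3.1]. For linear update functions it says the following. Let $k_a\in\mathbb R^N$ be asymptotically orthonormal and independent of $H$. Let $\kappa_j$ be fixed linear combinations of them, let $a_{ji}$ be fixed numbers, and define

$$y_j=\kappa_j+\sum_{i<j}a_{ji}\zeta_i,\qquad \zeta_j=\nabla H(y_j)-\sum_{i<j}a_{ji}\Gamma_{ji}^{m-1}y_i,\qquad \Gamma_{ji}=\lim_N\langle y_j,y_i\rangle .$$

Then these limits exist, $\langle\zeta_j,\zeta_i\rangle\to\Gamma_{ji}^m/m$, and $\langle\zeta_j,k_a\rangle\to0$. In [10] the $k_a$ are functions of one vector with independent entries. Taking them to be normalized indicators of its values, and using the rotation invariance of $H$, gives the form stated here.

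By (2.1), the same recursion in $\mathcal H$, with $\nabla h$ in place of $\nabla H$, gives $\zeta_j=\eta(y_j)$. It therefore has exactly these scalar products. Every finite sequence of gradient evaluations and fixed linear combinations can be written in this form.

With probability tending to one, $\nabla H$ is bounded and Lipschitz on each fixed ball, with constants independent of $N$. This is the usual $O(\sqrt N)$ bound on the injective norm of a Gaussian tensor. Coefficients that are continuous functions of scalar products may thus be replaced by their limits, one step at a time. This proves the lemma for the Euler scheme. The error of that scheme vanishes with the step size, uniformly in $N$ and also in $\mathcal H$. ∎

**Copies**

From now on we work in $\mathcal H$. The kicks and the map $\nabla h$ preserve the cone of vectors with nonnegative coefficients. So does the flow, by Picard iteration of the equation for $e^{\int z}x$ with $z(t)$ regarded as given. In particular $z\ge0$ and $\delta\le2$.

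A unit vector $x$ defines a probability $\mathsf P(\tau)=x_\tau^2$ on trees, with expectation $\mathsf E$. Let $X$ be the number of leaves of a tree, and $n_j$ the number with label $j$.

Suppose that the first few kicks are *shared* by the two copies and the remaining ones are *private*. One copy is then obtained from the other by renaming the private labels. Hence

$$Q(t)=\mathsf P(\text{the tree has no private label}). \tag{2.4}$$

## III. DISTANCE TO THRESHOLD AND SPEED OF DESCENT

**Near the threshold, trees are large**

**Lemma 2.** *Let $p\ge3$. Every unit vector has $\delta>0$ and satisfies*

$$\mathsf P(X<2^J)\le(p^3\delta J^2)^{2/p}\quad(J=1,2,\dots),\qquad \mathsf EX\ge\frac1{2p}\,2^{(2p^3\delta)^{-1/2}} . \tag{3.1}$$

*Proof.* The weight used below is the one behind the algorithmic threshold of [11,12]. We keep track of what is lost in the inequality.

Let $X_1,\dots,X_m$ be independent copies of $X$, with sum $Y$. Put $F(n)=\mathsf P(X<n)$ and $\alpha=(p-2)/2$. The components of $x$ and $\eta(x)$ with $n$ leaves have squared norms $\mathsf P(X=n)$ and $\mathsf P(Y=n)/m$. Therefore

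$$h\le\sum_n\sqrt{\frac{\mathsf P(X=n)\,\mathsf P(Y=n)}{m}}\le\frac12\,\mathsf EF(X)^\alpha+\frac1{2m}\,\mathsf EF(Y)^{-\alpha}. \tag{3.2}$$

Terms with $F(n)=0$ cause no difficulty, since $\mathsf P(Y=n)=0$ for them.

Realize $X_i$ as the quantile of a uniform variable $V_i\in[0,1]$, and let $V=\max_iV_i$. Then $F(X_i)\le V_i$. Also $F(Y)\ge V$, because $Y>\max_iX_i$. Since

$$\mathsf EV_1^\alpha=\frac1m\,\mathsf EV^{-\alpha}=\frac2p,$$

this already gives $h\le2/p$.

Now let $u_j=F(2^j)$ for $j\ge0$, so that $u_0=0$. If the two largest $V_i$ both lie in $(u_j,u_{j+1}]$, then $Y\ge2^{j+1}$ and $F(Y)\ge u_{j+1}$. On this event $V$ has density $m(u^{2\alpha}-u_j^{2\alpha})$. Inserting the gain in (3.2) gives

$$\delta\ge\frac p2\sum_{j\ge0}I(u_j,u_{j+1}),\qquad I(a,b)=\int_a^b(u^{-\alpha}-b^{-\alpha})(u^{2\alpha}-a^{2\alpha})\,du .$$

The function $I$ is homogeneous of degree $p/2$, so take $b=1$. Use

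$$u^{-\alpha}-1\ge\alpha(1-u),\qquad u^{2\alpha}-a^{2\alpha}\ge u^{2\alpha-1}(u-a),$$

and substitute $u=a+(1-a)r\ge r$. We get

$$\frac p2I(a,1)\ge\frac{p\alpha}{2}(1-a)^3\int_0^1(1-r)r^{2\alpha}dr=\frac{p-2}{4(p-1)}(1-a)^3\ge\frac{(1-a^{p/6})^3}{p^3}.$$

The last step uses $1-a^{p/6}\le(p/3)(1-a)$. Thus

$$\sum_{j\ge0}\big(u_{j+1}^{p/6}-u_j^{p/6}\big)^3\le p^3\delta .$$

Since $u_j\to1$, we have $\delta>0$. Hölder's inequality on the first $J$ terms gives the first bound in (3.1).

For the second we may assume $\mathsf EX<\infty$, and take $J=\lceil\log_2(p\,\mathsf EX)\rceil$. Markov's inequality gives $u_J^{p/2}\ge(1-1/p)^{p/2}\ge1/2$. Hence $2p^3\delta J^2\ge1$, while $2^J\le2p\,\mathsf EX$. ∎

**Above the threshold, the gradient is not too small**

**Lemma 3.** *Let $p\ge3$ and $c_0=1/18000$. Every unit vector with nonnegative coefficients satisfies $p\|v\|^2\ge c_0\delta^{5/2}$.*

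*Proof.* Write $z=2\cos\theta$ with $0<\theta\le\pi/2$. Define

$$y_k=B_x^kx,\qquad s_k=\langle x,y_k\rangle\ge0,\qquad s_{-1}=z/p,\qquad r_k=\langle y_k,v\rangle .$$

Equations (2.1) and (2.2) give, for $k\ge0$,

$$r_k=s_{k+1}-zs_k+s_{k-1},\qquad \|y_k\|^2=1+(m-1)\sum_{0\le j<k}s_j^2 .$$

If $v$ were small, $s_k$ would oscillate and become negative. To quantify this, solve the recursion with $s_0=1$:

$$s_k\sin\theta=f_k+\sum_{0\le j<k}r_j\sin((k-j)\theta),\qquad f_k=\sin\theta\cos k\theta+\Big(1-\frac2p\Big)\cos\theta\sin k\theta .$$

Here $f_k=\rho\sin(k\theta+\varphi)$ with $1/3\le\rho\le1$ and $0<\varphi\le\pi/2$. Let $K$ be an integer nearest to $(3\pi/2-\varphi)/\theta$. Then $1\le K\le2\pi/\theta$, and

$$f_K\le-\tfrac13\cos(\theta/2)<-\tfrac15 .$$

Since $s_K\ge0$, there is a first index $k\le K$ with $|s_k\sin\theta-f_k|\ge1/5$. For $j<k$ we have $s_j\sin\theta\le6/5$, and therefore $\|y_j\|\le\frac65\sqrt{mK}/\sin\theta$. It follows that

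$$\frac15\le\sum_{j<k}|r_j|\le\frac{6\sqrt m\,K^{3/2}}{5\sin\theta}\,\|v\| .$$

Finally $\sin^2\theta\ge\delta/2$ and $\theta^2\ge\delta$. Hence $m\|v\|^2\ge\delta^{5/2}/(72(2\pi)^3)\ge c_0\delta^{5/2}$. ∎

## IV. THE HESSIAN AND MARKED LEAVES

**Two commuting copies of the Hessian**

Add a label $*$, and let $\mathcal F$ be spanned by the trees with exactly one leaf so marked. Follow the path from the root to the mark. At each vertex, record the slot taken by the path and the $m-1$ other subtrees. This writes the tree uniquely as a *word* in such *letters*. Thus $\mathcal F$ is the full Fock space over the space of letters, with vacuum $\Omega=k_*$.

The trajectory defines a unit vector in the space of letters,

$$b(t)=m^{-1/2}\sum_{i=1}^m[x(t),\dots,\underset{i}{\bullet},\dots,x(t)] .$$

Let $L(t)$ attach $b(t)$ at the root end of a word, and let $R(t)$ attach it at the marked end. Both are isometries, and $L(t)$ is the restriction of $B_{x(t)}$ to $\mathcal F$. Put

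$$S=L+L^*,\qquad \tilde S=R+R^* .$$

These are the left and right semicircular operators of free probability [13]. The operator $z-S$ plays the role of the Hessian. The relation $\langle b(t),b(u)\rangle=\langle x(t),x(u)\rangle^{p-2}$ describes the turning of its eigenbasis seen in [1].

Clearly $\|S\|,\|\tilde S\|\le2$ and $S\Omega=\tilde S\Omega$. Moreover $S(t)$ commutes with $\tilde S(u)$ for all $t,u$. Indeed, $L$ commutes with $R$ and $L^*$ with $R^*$, while

$$[L(t)^*,R(u)]=-[L(t),R(u)^*]=\langle b(t),b(u)\rangle\,|\Omega\rangle\langle\Omega| .$$

Define propagators by $U(u,u)=W(u,u)=1$ and

$$\partial_tU(t,u)=(S(t)-z(t))\,U(t,u),\qquad \partial_tW(t,u)=W(t,u)\,(\tilde S(t)-z(t)).$$

Then

$$\|U(t,u)\|,\ \|W(t,u)\|\le e^{\Lambda(t)-\Lambda(u)},\qquad \Lambda(t)=\int_0^t\delta(u)\,du . \tag{4.1}$$

By the commutation, $W\Omega$ solves the same equation as $U\Omega$, so the two are equal. For $u\le u'\le t$ this yields

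$$U(t,u)\Omega=U(t,u')W(u',u)\Omega=W(u',u)\,U(t,u')\Omega . \tag{4.2}$$

**Counting leaves**

Let $D_j$ send a tree to the sum of the trees obtained by changing one of its labels $j$ into $*$. Then $\|D_jx\|^2=\mathsf En_j$.

**Lemma 4.** *For $t\ge t_j$,*

$$D_jx(t)=\sqrt{\varepsilon_j}\;g_j\,U(t,t_j)\Omega,\qquad g_j=\prod_{l>j,\ t_l\le t}\sqrt{1-\varepsilon_l}. \tag{4.3}$$

*Proof.* Rotate the plane $(k_j,k_*)$ by an angle $\phi$ at every leaf of every tree. This orthogonal map preserves $h$. It turns $x(t)$ into the trajectory whose $j$-th kick uses $k_j\cos\phi+k_*\sin\phi$.

That trajectory is smooth in $\phi$, and its derivative at $\phi=0$ is $y=D_jx$. The derivative equals $\sqrt{\varepsilon_j}\,\Omega$ just after kick $j$, and is multiplied by $\sqrt{1-\varepsilon_l}$ at each later kick.

Between kicks $y$ obeys the linearization of (2.3). The derivative of $\eta(x)$ is $Ly$. The derivative of $B_x^*x$ is $L^*y$, plus terms in which $y$ is contracted with a subtree of $x$. These terms vanish because $x$ contains no mark, and so does the derivative of $z$. Thus $\dot y=(S-z)y$. ∎

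By (2.4), (4.1) and (4.3),

$$1-Q(t)\le\sum_{i\ {\rm private}}\mathsf En_i\le\sum_{i\ {\rm private},\ t_i\le t}\varepsilon_i\,e^{2[\Lambda(t)-\Lambda(t_i)]}. \tag{4.4}$$

The next lemma works in the opposite direction. It says that a large tree can hardly avoid the private labels. Set

$$\pi_i=\mathsf P(n_i=1\text{ and all other labels are smaller than }i).$$

These events are disjoint, so $\sum_i\pi_i\le1$.

**Lemma 5.** *For every private kick $i$ with $t_i\le t$,*

$$\mathsf E[X;\ \text{no private label}]\le\frac{\pi_i}{\varepsilon_i}\,e^{2\Lambda(t_i)}\sum_{j\ {\rm shared}}\varepsilon_j . \tag{4.5}$$

*Proof.* Let $\Pi_i$ project onto the words whose letters contain only labels smaller than $i$. For $u<t_i$, the vector $b(u)$ is made of such letters. Hence $\Pi_i$ commutes with $\tilde S(u)$, and so with $W(t_i,t_j)$ for $j<i$. Equations (4.2) and (4.3) give

$$\Pi_iD_jx(t)=\sqrt{\frac{\varepsilon_j}{\varepsilon_i}}\;\frac{g_j}{g_i}\;W(t_i,t_j)\,\Pi_iD_ix(t),\qquad g_j\le g_i .$$

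Now $\|\Pi_iD_ix\|^2=\pi_i$. For a shared label $j$,

$$\|\Pi_iD_jx\|^2=\mathsf E[n_j;\ \text{all labels}<i]\ge\mathsf E[n_j;\ \text{no private label}].$$

Apply (4.1), use that $\Lambda$ is increasing, and sum over the shared labels. ∎

**The case $p=2$**

For $m=1$ every tree is a chain with a single leaf. By (4.3), $\|U(t,0)\Omega\|^2=\mathsf EX=1$ at all times, so a perturbation of the initial condition is never amplified. This agrees with the exact solution $x(t)\propto e^{Jt}x(0)$, where $J$ is the coupling matrix. That model also has negative Hessian eigenvalues at every finite time [1,4], so such eigenvalues are not enough to produce chaos. The additional ingredient for $p\ge3$ is Lemma 2.

## V. $p$-SPIN MODEL

Below, $c$ and $C$ are positive constants that depend only on $p$.

**Theorem.** *Let $p\ge3$ and $0\le t_w\le t$. In protocol (T) assume also $t\le T^{-3/5}$.*

*i) In both protocols,*

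$$1-Q(t)\le\varepsilon\,e^{C(t-t_w)^{1/3}} . \tag{5.1}$$

*ii) In both protocols, for $t\ge1$,*

$$0\le Q(t)\le C\left(\frac{t_w+\ln^3(t/\varepsilon)}{t}\right)^{4/(3p)} . \tag{5.2}$$

*In protocol (T) this bound persists at later times, with $t$ replaced by $T^{-3/5}$ on the right.*

*iii) In protocol (K),*

$$\frac1{2p}\,e^{c\,t^{1/3}-C\,t_w^{1/3}}\le A(t,t_w)\le e^{C(t^{1/3}-t_w^{1/3})} . \tag{5.3}$$

*Consequently, fix $0<q<1$ and let $t_q$ be the first time at which $Q\le q$. There is a constant $C_q$, depending only on $p$ and $q$, such that for all small $\varepsilon$*

$$t_w+c\ln^3(1/\varepsilon)\ \le\ t_q\ \le\ C_q\big(t_w+\ln^3(1/\varepsilon)\big). \tag{5.4}$$

*This holds for every $t_w$ in protocol (K), and for $t_w\le T^{-1/2}$ in protocol (T).*

We first treat protocol (K), which has one shared label $0$ and one private label $1$.

**Energy**

Between kicks, Lemma 3 gives $\dot\delta=-p\|v\|^2\le-c_0\delta^{5/2}$. Since $\delta\le2$, if there is no kick in $(u,t]$ then

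$$\delta(t)\le\Big(2^{-3/2}+\tfrac32c_0(t-u)\Big)^{-2/3}. \tag{5.5}$$

In particular

$$\Lambda(t_w)\le Ct_w^{1/3},\qquad \Lambda(t)-\Lambda(t_w)\le C(t-t_w)^{1/3}.$$

Together with (4.4), this proves (5.1).

**Growth of a small perturbation**

By (2.4), $\pi_1\le1-Q\le\mathsf En_1$. By (4.3) this reads

$$\|\Pi_1U(t,t_w)\Omega\|^2\le\frac{1-Q(t)}\varepsilon\le\|U(t,t_w)\Omega\|^2 .$$

As $\varepsilon\to0$, the trajectory converges uniformly on $[t_w,t]$ to the unkicked one. So $U$ converges in norm, and in the limit $U\Omega$ contains no label $1$. Therefore $A$ exists, and

$$A(t,t_w)=\|U(t,t_w)\Omega\|^2,$$

evaluated on the unkicked trajectory. The upper bound in (5.3) follows from (4.1) and from (5.5) with $u=0$.

On the same trajectory, (4.1)–(4.3) give

$$\mathsf EX=\|U(t,0)\Omega\|^2\le e^{2\Lambda(t_w)}A(t,t_w).$$

On the other hand, (3.1) and (5.5) give $\mathsf EX\ge e^{ct^{1/3}}/(2p)$. This proves the lower bound in (5.3).

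Comparing (3.1) with $\mathsf EX\le e^{2\Lambda(t)}$ also gives $\delta(t)\ge c(1+t)^{-2/3}$, in agreement with [5,6]. At long times $\ln A(t,0)$ is thus of the same order as $\Lambda(t)$, the time integral of the most unstable edge of the Hessian spectrum. The turning of the eigenbasis costs at most a constant factor in the exponent.

**Loss of memory**

Suppose that $\mathsf E[X;\text{ no private label}]\le M$, with $M\ge2$. Split (2.4) according to whether $X<2^J$, taking $J=\lceil\log_2(tM)\rceil$. Lemma 2 and Markov's inequality give

$$Q(t)\le\big(p^3\delta(t)J^2\big)^{2/p}+\frac1t . \tag{5.6}$$

By Lemma 5 we may take $M=e^{2\Lambda(t_w)}/\varepsilon$, so that

$$J\le C\big(t_w^{1/3}+\ln(t/\varepsilon)\big).$$

If $t\ge2t_w$, then (5.5) gives $\delta(t)\le Ct^{-2/3}$, and (5.6) becomes (5.2). If $t<2t_w$, then (5.2) is trivial once $C$ is large enough.

**Thermal noise**

With $\beta$ a standard Brownian motion in $\mathbb R^N$, the Langevin equation is

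$$dx=\big[v(x)-T(1-1/N)x\big]dt+\sqrt{2T}\,\big(d\beta-\langle x,d\beta\rangle x\big).$$

Choose a step $\Delta\le1/2$ such that $t_w/\Delta$ is an integer. Replace the noise by kicks of size $\varepsilon_j=2T\Delta$ at the times $t_j=j\Delta$, $j\ge1$, using the Gaussian vectors $(\beta(t_j)-\beta(t_{j-1}))/\sqrt\Delta$. The kicks up to time $t_w$ are shared.

The integral of $\langle x,d\beta\rangle x$ has norm $O(N^{-1/2})$, and the drift is Lipschitz uniformly in $N$. By Grönwall's inequality, the two processes differ by $O(\sqrt\Delta)+o_N(1)$ on bounded time intervals. Hence $Q$ exists, and it suffices to prove (5.1) and (5.2) for the kicked process, uniformly in $\Delta$.

A kick multiplies $h$ by $(1-\varepsilon_j)^{p/2}$, so it raises $\delta$ by at most $p\varepsilon_j=2pT\Delta$. Define

$$f(t)=\delta(t)-2pT(t_{j+1}-t)\qquad\text{for }t_j\le t<t_{j+1}.$$

This function has no upward jumps, and $\dot f\le2pT-c_0f_+^{5/2}$. The sum of $(2pT/c_0)^{2/5}$ and the right side of (5.5), taken at $u=0$, is a supersolution. Therefore

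$$\delta(t)\le C\big[(1+t)^{-2/3}+T^{2/5}\big]. \tag{5.7}$$

For $t\le T^{-3/5}$ the second term can be absorbed in the first. Then (4.4) gives

$$1-Q\le2T(t-t_w)\,e^{C(t-t_w)^{1/3}},$$

which implies (5.1) after increasing $C$.

For (5.2) we may assume $t\ge t_w+1$, since otherwise the bound is trivial. There are at least $1/(2\Delta)$ private kicks in $(t_w,t_w+1]$. Since $\sum_i\pi_i\le1$, one of them has $\pi_i\le2\Delta$. Applied to this kick, Lemma 5 allows

$$M=\frac{1+2Tt_w}{T}\,e^{2\Lambda(t_w+1)}\le\frac3T\,e^{C(1+t_w)^{1/3}} .$$

Equations (5.6) and (5.7) now give (5.2). For $t>T^{-3/5}$, repeat the argument with $T^{-3/5}$ in place of $t$ in the choice of $J$, and use $\delta(t)\le CT^{2/5}$.

**Separation time**

Put $\ell=\ln(1/\varepsilon)$ and assume $\varepsilon\le(1-q)^2$. If $Q(t)\le q$, then (5.1) forces $C(t-t_w)^{1/3}\ge\ell/2$. This is the lower bound in (5.4).

At $t=K(t_w+\ell^3)$, the fraction in (5.2) is at most $4/K+4(\ln^3t)/t$, and $t\ge K\ln^32$. Thus $Q\le q$ once $K$ is large enough in terms of $p$ and $q$. In protocol (T), this time is below $T^{-3/5}$ when $t_w\le T^{-1/2}$ and $T$ is small. The proof is complete. ∎

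## VI. CONCLUSIONS

The border picture of [1] suggests that an aging glass has not yet chosen its route. For the spherical $p$-spin model we have proved this and found the time scale. At no age is the descent safe from a perturbation: any kick, however small, eventually makes two copies orthogonal. Yet the Lyapunov exponent is zero, and predicting the configuration at time $t$ requires a number of digits of the initial condition of order $t^{1/3}$ only.

Several questions remain open. The limit $N\to\infty$ is taken first, so we make no claim about the minimum in which a finite system ends. The constants in (5.3) do not match, and its lower bound is informative only when $t/t_w$ is large. We do not expect the exponent $4/(3p)$ to be optimal. Finally, putting $\varepsilon=1/N$ in (5.4) suggests that a microscopic perturbation becomes macroscopic at a time of order $\ln^3N$. This is a conjecture, since our estimates are not uniform in $N$ on that scale.
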